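\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathbf E}
\newcommand{\Em}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Sup-norms of typical eigenforms]{On the sup-norm of a typical Hecke eigenform on a compact quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be an $L^2$-normalized Hecke eigenform of analytic conductor $C$ on a quaternion division algebra over $\Q$. The random wave model predicts that $\|\phi\|_\infty$ stays within constant multiples of $\sqrt{\log C}$, apart from rare exceptions.

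We examine this prediction for Maass forms of large eigenvalue and for newforms of large prime power level. In both families we prove the predicted lower bound outside a set of arbitrarily small density, and we disprove the predicted upper bound. For every $K\ge1$, a proportion $\gg K^{-4}$ of the forms satisfies $\|\phi\|_\infty\ge K\sqrt{\log C}$. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The order of growth of the sup-norm of an automorphic form is known in few cases. Xia \cite{Xia} determined it for holomorphic forms of large weight. Hu, Nelson and Saha \cite{HNS} determined it in the conductor aspect for holomorphic forms of minimal type. In both works the lower bound comes from one Fourier coefficient, high in a cusp. As noted in \cite{HNS}, for general newforms the only known lower bound is $\|\phi\|_\infty\gg1$.

This paper concerns lower bounds when there is no cusp. We replace the single Fourier coefficient by a toric period, and let the torus depend on the form.

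Fix a quaternion division algebra $\mathbf B$ over $\Q$, of discriminant $N$. We consider two families $\F$, each with a parameter $T\to\infty$.

\medskip
\textbf{Case 1: The eigenvalue aspect.} The algebra is indefinite, $\OO$ is a maximal order, and $X=\OO^1\backslash\mathbb H$. The family consists of the Hecke--Maass forms on $X$ of eigenvalue $\frac14+t^2$, with $T\le t\le2T$.

\textbf{Case 2: The conductor aspect.} The algebra is definite, $\ell\nmid N$ is a fixed odd prime, and $X$ is the set of ideal classes of an Eichler order of level $\ell^n$. The family consists of the Hecke eigenfunctions on $X$ corresponding to newforms of weight $2$ and level $N\ell^n$. We put $T=\ell^{n/2}$.

\medskip
We normalize $\|\phi\|_2=1$ for the natural probability measure on $X$. In each case $|\F|\asymp T^2$, and the analytic conductors are $\asymp T^2$.

\subsection{Lower bounds in the sup-norm problem}
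For Gaussian models of eigenfunctions the sup-norm has order $\sqrt{\log T}$; see \cite{BL}, and \cite{HLWY} for random cusp forms. When $K$ is large, it exceeds $K\sqrt{\log T}$ with probability at most $T^{-cK^2}$. Numerical work on arithmetic surfaces is compatible with such models \cite{HR,ABST}.

Exceptions are known. In Case 1, Iwaniec and Sarnak \cite{IS} found a sequence with $\|\phi\|_\infty\gg\sqrt{\log\log T}$. Mili\'cevi\'c \cite{Mil} found one with $\|\phi\|_\infty\ge\exp(c\sqrt{\log T/\log\log T})$, and Lau \cite{Lau} obtained large values for squarefree levels. These arguments produce sparse sequences, and the Gaussian prediction has been expected to hold generically; see the discussion in \cite{Mic}. We are not aware of an earlier proof, in either case, that the sup-norm tends to infinity along a set of positive density.

\begin{theorem}\label{t:main}
Let $\F$ be as in Case 1 or Case 2.
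\begin{enumerate}
\item For each $\eps>0$ there is $c>0$ such that, for all large $T$,
\[
\#\{\phi\in\F:\ \|\phi\|_\infty\ge c\sqrt{\log T}\}\ge(1-\eps)|\F|.
\]
\item Fix $0<\alpha<\frac12$. For all large $T$, uniformly for $1\le K\le(\log T)^\alpha$,
\[
\#\{\phi\in\F:\ \|\phi\|_\infty\ge K\sqrt{\log T}\}\gg K^{-4}|\F|.
\]
\end{enumerate}
Both statements hold with $\|\phi\|_\infty$ replaced by the maximum of $|\phi|$ over the CM points of discriminant $D$ with $|D|\le(\log T)^5$.
\end{theorem}

By part (2), no bound $\|\phi\|_\infty\ll\sqrt{\log T}$ holds on a set of density one. Moreover, the mean of $\|\phi\|_\infty^4$ is $\gg(\log T)^2\log\log T$. The last assertion of the theorem involves only $(\log T)^{O(1)}$ points, on which a Gaussian function has maximum $O(\sqrt{\log\log T})$. On these points the model therefore fails for almost all forms.

\subsection{Periods of genus characters}
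Let $\phi$ correspond to the representation $\pi$ of $\mathrm{PGL}_2$. Waldspurger's formula for the genus character attached to $D=d_1d_2$ gives, roughly,
\[
\|\phi\|_\infty^2\gg\frac{L(\frac12,\pi\otimes\chi_{d_1})}{\sqrt{|d_1|}}\cdot\frac{L(\frac12,\pi\otimes\chi_{d_2})}{\sqrt{|d_2|}}.
\]
This factorization is familiar from \cite{KS}. It lets us choose $d_1$ and $d_2$ separately, so that we need only second moments of $L$-functions of degree two.

According to Keating and Snaith \cite{KeS}, $\log L(\frac12,\pi\otimes\chi_d)$ should resemble a Gaussian of mean $-v/2$ and variance $v\approx\log\log T$. The expected number of $d$ with $L(\frac12,\pi\otimes\chi_d)\ge U\sqrt{|d|}$ is then of order $U^{-2}\log T$, and these $d$ have size about $(\log T)^2$ when $U\approx\sqrt{\log T}$. So each of the two factors should reach $\sqrt{\log T}$, with a polynomial tail.

To detect such $d$ without losing more than a constant, we use a resonator in the sense of Soundararajan \cite{Sou} and Mili\'cevi\'c \cite{Mil}. A usual resonator imitates a power of an Euler product. Ours imitates a bump function of the logarithm of that product, which keeps the variance under control. Second moment arguments with localization of this kind are known from the study of large deviations of $L$-functions; compare \cite{RS,AB}.

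\subsection{Further remarks}
We prove no upper bound for the sup-norm. Nor does the argument cover the forms of minimal type of \cite{HNS}: a minimal vector transforms under its torus by a character which is not quadratic, so the $L$-function does not factor. The threshold for $T$ is ineffective, because we use Siegel's theorem.

\subsection*{Notations}
We write $\chi_d$ for the Kronecker symbol, and $\omega(m)$ for the number of distinct primes dividing $m$. All $L$-functions omit the archimedean factor and have centre $\frac12$. Implied constants may depend on $N$, $\ell$, $\alpha$, and on the fixed data $h,\delta,\eta,\sigma$ introduced below. Dependence of implied constants on the parameter $P_0$ is always displayed. Terms $o(1)$ refer to $T\to\infty$ with $P_0$ fixed. The letter $C$ denotes a constant which may change from line to line.

\section{Periods and traces}

\subsection{Preliminaries on the families}
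Write $L(s,\pi)=\sum\lambda(m)m^{-s}$, and let $\varepsilon_\phi$ be its root number. For an odd fundamental discriminant $d$ coprime to the level,
\begin{equation}\label{e:root}
\varepsilon(\pi\otimes\chi_d)=\varepsilon_\phi\cdot
\begin{cases}\chi_d(N)&\text{in Case 1},\\ \chi_d(-N\ell^n)&\text{in Case 2}.\end{cases}
\end{equation}

In Case 2, let $\PP$ and $\E$ denote probability and expectation for the uniform measure on $\F$. In Case 1, fix a nonzero smooth function $h\ge0$ with compact support in $(0,\infty)$, and weight each Hecke--Maass form proportionally to $h(t/T)$. It suffices to prove Theorem \ref{t:main} for these measures. Indeed, by Weyl's law, we may take $h\ge1_{[1,2]}$ for part (1) and $h\le1_{[1,2]}$ for part (2).

We compare the family with a random model, whose expectation is denoted by $\Em$. In the model the $\lambda(p)$ are independent:
\begin{itemize}
\item for $p$ not dividing the level, $\lambda(p)\in[-2,2]$ follows the Plancherel measure;
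\item for $p\mid N$, $\lambda(p)=\pm p^{-1/2}$ with equal probabilities;
\item in Case 2, $\lambda(\ell)=0$.
\end{itemize}
We extend $\lambda$ by the Hecke relations. Then $\Em\lambda(m)=m^{-1/2}$ if $m$ is a square (prime to $\ell$ in Case 2), and $\Em\lambda(m)=0$ otherwise. In Case 1 the model also contains an independent variable $t>0$, with density proportional to $h(t/T)t$.

\begin{proposition}\label{p:wald}
Let $d_1>0>d_2$ be coprime odd fundamental discriminants and let $D=d_1d_2$. Suppose that each $p\mid N$ is inert in $\Q(\sqrt D)$ and, in Case 2, that $\ell$ is split. Then some CM point $z$ of discriminant $D$ satisfies
\[
|\phi(z)|^2\gg\frac{L(\frac12,\pi\otimes\chi_{d_1})L(\frac12,\pi\otimes\chi_{d_2})}{\sqrt{|D|}\,L(1,\chi_D)^2L(1,\ad\pi)}.
\]
\end{proposition}

\begin{proof}
Let $(z_{\mathfrak a})$ be an orbit of CM points under the class group, and let $\chi$ be a class group character. The explicit Waldspurger formula gives
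\[
\Big|\sum_{\mathfrak a}\chi(\mathfrak a)\phi(z_{\mathfrak a})\Big|^2\asymp\sqrt{|D|}\,\frac{L(\frac12,\pi\times\chi)}{L(1,\ad\pi)}.
\]
For Case 1 see \cite[Theorem 4.1]{MW}. There is no dependence on $t$, since the gamma factors of the numerator and of the denominator are both constant multiples of $|\Gamma(\frac12+it)|^2$. For Case 2 see \cite[Theorem 1.2]{CST}, where the Petersson norm is $\asymp\ell^nL(1,\ad\pi)$ and the mass of $X$ is $\asymp\ell^n$. Take for $\chi$ the genus character attached to $(d_1,d_2)$, and apply the class number formula.
\end{proof}

\subsection{Dirichlet polynomials}
Let $\delta>0$ be a small absolute constant and put $Y=T^\delta$. Let $P_0$ be a large constant, exceeding $N$ and $\ell$, and put $M=8\prod_{p\le P_0}p$.

Fix an even smooth probability density $\psi$, supported in $[-1,1]$, such that
\[
\Psi(\zeta):=\int\psi(u)e^{\zeta u}\,du\ll\exp\big(|\re\zeta|-|\zeta|^{1/2}\big).
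\]
One may convolve the uniform densities on $[-a_k,a_k]$, where $a_k$ is proportional to $k^{-3/2}$ and $\sum a_k=1$. Define
\begin{equation}\label{e:V}
V(x)=\frac1{2\pi i}\int_{(1)}\Psi(\zeta)x^{-\zeta/\log Y}\frac{d\zeta}\zeta=\int_{\log x/\log Y}^\infty\psi(u)\,du .
\end{equation}
Thus $V(x)=1$ for $x\le1/Y$, and $V(x)=0$ for $x\ge Y$.

In Case 1, put $V_*=V$ and $X_d=|d|\sqrt N\,t/2\pi$. In Case 2, put $X_d=|d|\sqrt N\,T/2\pi$ and $V_*(x)=\int_0^\infty V(x/y)e^{-y}dy$; this inserts a factor $\Gamma(1+\zeta/\log Y)$ into \eqref{e:V}. For fundamental discriminants $d$ with $(d,M)=1$ and $|d|\le(\log T)^3$, set
\[
Q_d=\prod_{p\le P_0}L_p(\tfrac12,\pi\otimes\chi_d)^{-1},\qquad
A_d=Q_d\sum_m\frac{\lambda(m)\chi_d(m)}{\sqrt m}V_*\Big(\frac m{X_d}\Big).
\]
Set also
\[
J=\sum_{(m,M)=1}\frac{\lambda(m^2)}mV\Big(\frac m{TY^2}\Big).
\]
These quantities are real, and they make sense in the model. The factor $Q_d$ is a polynomial in the $\lambda(p)$ with $p\le P_0$, and $0<Q_d\ll_{P_0}1$. The terms of $A_d$ with $m>X_dY^2$ are negligible, both in the family and in the model.

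\begin{lemma}\label{l:afe}
We have
\begin{align*}
Q_dL(\tfrac12,\pi\otimes\chi_d)&=(1+\varepsilon(\pi\otimes\chi_d))A_d+o(1),\\
J&=L^{(M)}(1,\ad\pi)/\zeta^{(M)}(2)+o(1),
\end{align*}
where the superscript removes the Euler factors at $p\mid M$.
\end{lemma}

\begin{proof}
Apply the approximate functional equation with the even function $\Psi(z\log Y)$. In Case 2 this gives the first formula exactly. In Case 1, integrate on $\re z=5/8$. The Dirichlet series converges absolutely there, by the Kim--Sarnak bound \cite{Kim}. The range $|z|>T^{1/4}$ is negligible. For $|z|\le T^{1/4}$, Stirling's formula shows that the conductor and gamma factors contribute $X_d^z(1+O((1+|z|)^2/T))$. The resulting error is $O(T^{-1}(X_dY)^{5/8})=o(1)$.

The Dirichlet series underlying $J$ is $L^{(M)}(s,\ad\pi)/\zeta^{(M)}(2s)$. Since $\pi$ is a twist of the Steinberg representation at $p\mid N$, it is not dihedral, so $L(s,\ad\pi)$ is entire. Its analytic conductor is $O(T^2)$; for Case 2 see \cite{NPS}. Move the contour to $\re s=3/4$ and use the convexity bound, which is unconditional by \cite{Li}. The error is $O_{P_0,\eps}(T^{1/4+\eps}(TY)^{-1/4})=o(1)$.
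\end{proof}

\subsection{The trace formula}

\begin{proposition}\label{p:trace}
Fix $C$, and let $\delta$ be small in terms of $C$. Let
\[
F=\sum_{m\le T^2Y^C}b(m,t)\lambda(m),\qquad (t\partial_t)^kb(m,t)\ll_kY^Cm^{-1/2}\quad(k\ge0),
\]
with no dependence on $t$ in Case 2. Then $\E F=\Em F+O(T^{-1/4})$. If $b$ is supported on $m\le TY^C$, then also $\E[\varepsilon_\phi F]=O(T^{-1/4})$.
\end{proposition}

\begin{proof}
\emph{Case 1.} For $m\ne0$, the number $\sqrt{|m|}\,\lambda(m)$ is the eigenvalue of the Hecke operator formed from the elements of $\OO$ of norm $m$. This defines $\lambda(m)$ for $m<0$. We have $\varepsilon_\phi\lambda(m)=\pm\sqrt N\lambda(-Nm)$, with a fixed sign.

Let $H(r)=h(|r|/T)b(|m|,|r|)$, divided by $Y^C|m|^{-1/2}$. Its Fourier transform satisfies $g(u)\ll_AT(1+T|u|)^{-A}$. Truncate $g$ smoothly to $|u|\le Y/T$. This changes $H$ by $O(T^{-100}(1+|r|)^{-100})$ on the spectrum, where the original $H$ is taken to vanish at imaginary $r$. Selberg's trace formula for Hecke operators (see \cite[Chapter V]{Hej}) now gives
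\begin{multline*}
\sum_\phi H(t_\phi)\lambda_\phi(m)=\frac{1_{m=\square}}{\sqrt{|m|}}\,\frac{\operatorname{area}(X)}{4\pi}\int H(r)\,r\tanh(\pi r)\,dr\\
+O_\eps\Big(\sum_a|a^2-4m|^\eps\,|I(a,m)|\Big).
\end{multline*}
Here $a$ runs over the integers for which $\Delta=a^2-4m$ is not a square. We have used that the conjugacy classes of trace $a$ and norm $m$, weighted by the volumes of their centralizers, have total weight $O_\eps(|\Delta|^{1/2+\eps})$.

If $\Delta>0$, then $I=g(u)$. The length $u$ is given by $|a|=2\sqrt m\cosh(u/2)$ for $m>0$, and by $|a|=2\sqrt{|m|}\sinh(u/2)$ for $m<0$. If $\Delta<0$ and $a=2\sqrt m\cos\theta$, then
\[
I=\int H(r)\frac{e^{-2\theta r}}{1+e^{-2\pi r}}\,dr .
\]
So $I\ll T$ always, and $I$ is negligible unless $u$, $\theta$ or $\pi-\theta$ is at most $Y/T$.

For $0<m\le T^2Y^C$, this restricts us to $0<|a^2-4m|\le Y^{O(1)}$. The sum of $m^{-1/2}$ over all such pairs $(a,m)$ is $Y^{O(1)}$. The total error is therefore $TY^{O(1)}$, against a total mass $\asymp T^2$. For $-NTY^C\le m<0$ only $a=0$ survives, and the total error is $T^{3/2}Y^{O(1)}$. Both claims follow.

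\emph{Case 2.} We may assume that $\ell\nmid m$. Let $\mathcal V_j$ be the space of functions at level $\ell^j$. By newform theory, the trace of a Hecke operator on the span of $\F$ is its trace on the virtual space $\mathcal V_n-2\mathcal V_{n-1}+\mathcal V_{n-2}$.

Let $\OO_1,\dots,\OO_k$ be the left orders of the ideal classes of a maximal order. The operator with eigenvalues $\sqrt m\,\lambda(m)$ has trace
\[
\sum_i\frac1{|\OO_i^\times|}\sum_{\gamma\in\OO_i,\ \operatorname{nr}\gamma=m}f_j(\gamma)
\]
on $\mathcal V_j$, where $f_j(\gamma)$ counts the fixed points of $\gamma$ on $\mathbb P^1(\Z/\ell^j)$. The scalar $\gamma$ give the main term.

For nonscalar $\gamma$ of trace $a$, the fixed points are the zeros of a binary quadratic form of discriminant $\Delta=a^2-4m<0$. By Hensel's lemma, $f_j(\gamma)\ll\ell^{v_\ell(\Delta)/2}\ll\sqrt m$, and $f_j(\gamma)$ is constant for $j>v_\ell(\Delta)$. Hence only those $a$ with $\ell^{n-2}\mid\Delta$ contribute.

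A fixed definite ternary form represents $|\Delta|$ in $O_\eps(|\Delta|^{1/2+\eps})$ ways. So each such $a$ contributes $TY^{O(1)}$ to $\sum_\phi\lambda_\phi(m)$. There are $TY^{O(1)}$ such pairs $(a,m)$, and all have $m\gg T^2$. The total error is again $TY^{O(1)}$.

Finally, $\varepsilon_\phi\lambda(m)$ is a fixed sign times $\sqrt N\lambda(Nm)$ times the Atkin--Lehner eigenvalue at $\ell$. The trace of the corresponding operator on the span of $\F$ is its trace on $\mathcal V_n$ minus that of the analogous operator on $\mathcal V_{n-2}$.

The trace on $\mathcal V_j$ counts elements of norm $\ell^jNm$ which generate the Atkin--Lehner ideal at $\ell$ of an Eichler order. Such an element has trace divisible by $\ell^j$, hence zero when $m\le TY^C$. Viewed as an element of $\OO_i$, it determines the Eichler order. The count is therefore $O_\eps((\ell^jm)^{1/2+\eps})$. This gives $\sum_\phi\varepsilon_\phi\lambda_\phi(m)\ll TY^{O(1)}$, and we conclude as in Case 1.
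\end{proof}

\section{Localized resonators and their moments}

\subsection{Generalities on discriminants}\label{s:disc}
Let $\eta>0$ be a small constant, chosen in the proof of Proposition \ref{p:mom}. Put
\[
P=Y^\eta,\qquad v=\sum_{P_0<p\le P}\frac1p=\log\log T+O_{P_0}(1),\qquad \rho=P_0^{-1/2}.
\]
Fix $0<\sigma<1$ and $u_0>0$, and let $u_1,u_2\in[u_0,(\log T)^{1-\sigma}]$. Terms $o(1)$ may depend on $u_0$, but they are uniform in $u_1,u_2$. Fix classes $a_1,a_2\in(\Z/M)^\times$, both congruent to $1$ modulo $4$.

For an integer $d\neq0$, put $i=1$ if $d>0$ and $i=2$ if $d<0$, and define
\[
x_d=v+\tfrac12\log|d|+\log u_i,\qquad \varpi_d=\frac{e^{-x_d^2/2v}}{\sqrt{2\pi v}}.
\]
Let $\D_i^*$ be the set of $d\equiv a_i\pmod M$, of the corresponding sign, with $|x_d-2v|\le\sqrt v$. For such $d$,
\begin{equation}\label{e:size}
(\log T)^\sigma\le|d|\le(\log T)^{2+o(1)},\qquad \varpi_d\asymp\frac1{u_i^2|d|\sqrt v}.
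\end{equation}
Let $\D_i$ consist of the squarefree $d\in\D_i^*$ with $\sum_{p\mid d}1/p\le\rho$. These are fundamental discriminants. Put $\D=\D_1\cup\D_2$ and $\Pi_i=\sum_{d\in\D_i}\varpi_d$. For distinct $d,d'\in\D$, put
\[
\beta(d,d')=\Big|\sum_{P_0<p\le P}\frac{\chi_d(p)\chi_{d'}(p)}p\Big|.
\]

\begin{lemma}\label{l:disc}
For $T$ large, $\Pi_i\asymp1/(Mu_i^2)$, and $\beta(d,d')=o(v)$ uniformly. For each fixed $C$ and each $d'\in\D$,
\begin{equation}\label{e:avg}
\sum_{d\in\D_i,\ d\ne d'}\varpi_d\big(e^{C\beta(d,d')}-1+1_{(d,d')>1}\big)\ll_C\rho\,\Pi_i .
\end{equation}
\end{lemma}

\begin{proof}
Give $\D_i^*$ the probability measure proportional to $1/|d|$. If $(q,M)=1$, each class modulo $q$ has probability $1/q+O_{P_0}((\log T)^{-\sigma})$, and the zero class has probability $O_{P_0}(1/q)$.

It follows that the probability of a square factor, and the mean of $\sum_{p\mid d}1/p$, are both $O(1/P_0)+o(1)$. So $\D_i$ has probability at least $\frac12$, and \eqref{e:size} gives the size of $\Pi_i$. In the same way, $(d,d')>1$ has probability $O(\rho)$.

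Let $\chi^*$ be the primitive character inducing $\chi_d\chi_{d'}$. It is nonprincipal, with conductor at most $Q=(\log T)^6$. The Siegel--Walfisz theorem gives
\begin{equation}\label{e:beta}
\beta(d,d')=|\log L^{(M)}(1,\chi^*)|+O(\rho).
\end{equation}
By Siegel's theorem, this is $o(\log Q)=o(v)$.

We now use \cite[Proposition 2.2]{GS}. It provides $A=A(\sigma)$ such that, for all but $Q^{\sigma/12}$ primitive characters of conductor at most $Q$,
\[
L(1,\chi^*)=(1+o(1))\prod_{p\le(\log Q)^A}(1-\chi^*(p)/p)^{-1}.
\]
For fixed $d'$, the map $d\mapsto\chi^*$ is injective. The exceptional $d$ thus have probability at most $(\log T)^{-\sigma/2+o(1)}$. Since $e^{C\beta}=(\log T)^{o(1)}$, they contribute $o(\Pi_i)$ to \eqref{e:avg}.

For the other $d$ we have $\beta=\beta'+O(\rho)$, where $\beta'$ is the same sum restricted to $p\le(\log Q)^A$. We average $\beta'$ over $\D_i^*$. Expanding the square and using equidistribution in residue classes shows that $\beta'^2$ has mean $O(\rho^2)$.

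The primes exceeding $Z=\frac\sigma3\log\log T$ contribute $O_A(1)$ to $\beta'$. Also, $d$ is equidistributed modulo $\prod_{P_0<p\le Z}p$. Hence $e^{2C\beta'}$ has mean $\ll_C\prod_p\cosh(2C/p)\ll_C1$. Now \eqref{e:avg} follows from $e^{C\beta}-1\le C\beta e^{C\beta}$ and Cauchy--Schwarz.
\end{proof}

\subsection{The resonators}
For $d\in\D$ define the real numbers
\[
c_d(k)=\frac1{2\pi i}\int_{(0)}s^k\exp\Big(-s^4+\frac v2s^2-x_ds\Big)\,ds .
\]
Let $\mathcal P$ be the product of the primes in $(P_0,P]$, and set
\[
R_d=\sum_{m\mid\mathcal P}c_d(\omega(m))\frac{\lambda(m)\chi_d(m)}{\sqrt m}V\Big(\frac mY\Big),
\qquad
y_d=\frac{A_d}{e^{x_d-v/2}}=\frac{A_d}{u_i\sqrt{|d|}\,e^{v/2}} .
\]
The sum $R_d$ has length at most $Y^2$, and $c_d(\omega(m))\ll\omega(m)!\le m$.

The function
\[
w(y)=\frac1{2\pi i}\int_{(0)}e^{-s^4+sy}\,ds
\]
is real and nonzero, and it decays faster than any exponential. One should think of $R_d$ as the value of $w$ at $\sum_{P_0<p\le P}\lambda(p)\chi_d(p)p^{-1/2}-x_d$, although the proofs do not use this.

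\subsection{The main result}

\begin{proposition}\label{p:mom}
There are real numbers $m_d(a,r)=O(1)$, with $m_d(0,2)$ and $m_d(1,2)$ positive and $\asymp1$, such that the following holds for large $T$.

Let $d$ run over at most three distinct elements of $\D$. Let $r_d\in\{2,4\}$, and let $a_d,b\ge0$ be integers with $2b+\sum a_d\le2$. Then
\begin{equation}\label{e:mom}
\E\Big[J^b\prod_dy_d^{a_d}R_d^{r_d}\Big]
=\prod_d\varpi_d\cdot\Big(\prod_dm_d(a_d,r_d)+O\Big(\rho+\sum_{d\ne d'}\big(e^{C\beta(d,d')}-1\big)\Big)\Big).
\end{equation}
Moreover, $\E[\varepsilon_\phi\,y_d^aR_d^2]=O(T^{-1/4})$ for $a=0,1$.
\end{proposition}

\begin{proof}
\emph{Step 1: Passage to the model.}
By the Hecke relations, a product of two $A_d$'s has the shape required in Proposition \ref{p:trace}. So does a single $A_d$, and so does $J$. Multiplication by boundedly many $R_d$'s changes the length and the coefficient bound by $Y^{O(1)}$. This fixes the choice of $\delta$ and proves the last assertion. Since $\varpi_d\ge(\log T)^{-O(1)}$, it remains to prove \eqref{e:mom} in the model, for fixed $t\asymp T$.

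\emph{Step 2: Mellin transforms.}
Index the factors of the product by $j$. Open each cutoff by \eqref{e:V}, with a variable $\zeta_j$ on $\re\zeta_j=1$, and write $z_j=\zeta_j/\log Y$. Each factor $R_d$ has a further variable $s_j$, from the definition of $c_d$. For each factor $y_d$ put $s_j=1$. Let $d_j$ be the discriminant attached to a factor of either kind, and put
\[
\Sigma_d=\sum_{j:\,d_j=d}s_j,\qquad\tau_d=\im\Sigma_d .
\]
For the factors $R_d$, move the contours to $\re s_j=(x_d/v-a_d)/r_d$, so that $\re\Sigma_d=x_d/v$. Write $S=2+\max|s_j|$ and $\Xi=2+\max|\zeta_j|$.

The expectation of the resulting Dirichlet series converges absolutely, and by independence it is an Euler product $\prod_pM_p$.

For $p\le P_0$, the factor $M_p$ is the expectation of a product of at most two ratios $L_p(\frac12+z_j)/L_p(\frac12)$. It is therefore $1+o(\Xi)$.

For $p>P_0$, write $\chi_j=\chi_{d_j}(p)$. Then $M_p$ is the expectation of a product of terms
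\[
\sum_{k\ge0}\frac{\lambda(p^k)\chi_j^k}{p^{k(1/2+z_j)}},\qquad
1+1_{p\le P}\frac{s_j\lambda(p)\chi_j}{p^{1/2+z_j}},\qquad
\sum_{k\ge0}\frac{\lambda(p^{2k})}{p^{k(1+z_j)}},
\]
coming from $y_d$, $R_d$ and $J$ respectively. Put
\[
q_p=\sum_{j<k}s_js_k\chi_j\chi_k\,p^{-1-z_j-z_k},
\]
summed over pairs of factors $y_d$ or $R_d$, with the $R_d$ omitted when $p>P$.

Recall that $\Em\lambda(p)=0$, $\Em\lambda(p)^2=1+1/p$ and $\Em\lambda(p^2)=1/p$. For $S^2\le p$ these give $M_p=1+q_p+O(S^3p^{-3/2})$. Using trivial bounds for $S^2>p$, we get in all cases $|M_pe^{-q_p}-1|\le\exp(CS^3p^{-3/2})-1$. Consequently
\begin{equation}\label{e:euler}
\prod_{p>P_0}M_p=\big(1+O(\rho\,e^{CS^3})\big)\exp\Big(\sum_{j<k}s_js_kL_{jk}\Big).
\end{equation}
Here $L_{jk}=\sum\chi_{d_j}(p)\chi_{d_k}(p)p^{-1-z_j-z_k}$. The sum is over all $p>P_0$ if both factors are $y$'s, and over $P_0<p\le P$ otherwise.

\emph{Step 3: The prime sums.}
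Mertens' estimates give
\[
\sum_{p\le P}\frac{|p^{-z_j-z_k}-1|}p\ll\log(1+\eta\,\Xi),\qquad
\sum_{p>P}p^{-1-2/\log Y}\ll1+\log(1/\eta),
\]
with constants independent of $\eta$. If $d_j=d_k$, it follows that
\begin{equation}\label{e:same}
L_{jk}=v+O\big(\rho+\log(1+\eta\,\Xi)\big),
\end{equation}
with an additional error $O(1+\log(1/\eta))$ when both factors are $y$'s.

If $d_j\ne d_k$, then
\begin{equation}\label{e:diff}
L_{jk}=\pm\beta(d_j,d_k)+O\Big(\min\Big(\log\Xi,\ \frac{\Xi}{\sqrt{\log T}}\Big)\Big),
\end{equation}
where the sign depends only on $d_j,d_k$. The first bound follows from the estimates just stated. For the second, the primes up to $\exp(\sqrt{\log T})$ satisfy $p^{-z_j-z_k}=1+O(\Xi\log p/\log T)$. The larger primes are handled by Siegel--Walfisz and partial summation.

\emph{Step 4: Extraction of the Gaussian factor.}
Fix $d$. Combine the term $v$ of \eqref{e:same}, the factors $\exp(\frac v2s_j^2-x_ds_j)$ from $c_d$, and the normalization of $y_d$. The result is exactly
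\[
\exp\Big(\frac v2\Sigma_d^2-x_d\Sigma_d\Big)=\varpi_d\sqrt{2\pi v}\,e^{-v\tau_d^2/2}.
\]
Put $X_j=Y$, $T$ or $TY^2$ for a factor $R_d$, $y_d$ or $J$ respectively. On the variables attached to $d$, define
\begin{gather*}
d\nu_d=\sqrt{2\pi v}\,e^{-v\tau_d^2/2}\prod_{R\text{-factors}}e^{-s_j^4}\frac{ds_j}{2\pi i}\ \prod_{j:\,d_j=d}\Psi(\zeta_j)X_j^{z_j}\frac{d\zeta_j}{2\pi i\zeta_j},\\
K_d=\exp\Big(\sum_{j<k,\ d_j=d_k=d}s_js_k(L_{jk}-v)\Big),\qquad m_d(a_d,r_d)=\int K_d\,d\nu_d .
\end{gather*}
The number $m_d$ is real by conjugation symmetry, and it does not depend on $t$. Each $\zeta_j$-measure has total mass $V(1/X_j)=1$.

Let $\nu$ be the product of the $\nu_d$ and, if $b=1$, the $\zeta$-measure of $J$. Our expectation equals
\[
\prod_d\varpi_d\int K^\times\prod_dK_d\,d\nu .
\]
The function $K^\times$ is the product of the following:
\begin{itemize}
\item the first factor on the right of \eqref{e:euler};
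\item the $M_p$ for $p\le P_0$, the factors $(X_d/T)^{z_j}$, and in Case 2 the factors $\Gamma(1+z_j)$, each of which is $1+o(\Xi)$;
\item the exponentials of $s_js_k$ times the errors in \eqref{e:diff};
\item the factors $\exp(\pm\beta(d,d')\Sigma_d\Sigma_{d'})$.
\end{itemize}

Let $\beta$ be the largest $\beta(d,d')$ that occurs, or $0$ if there is only one $d$. We have $|\Sigma_d|\le3+|\tau_d|$ and $\beta=o(v)$. Therefore
\[
|K^\times-1|\ll(\rho+\beta)e^{C\beta}\,W,\qquad W:=e^{CS^3}\,\Xi^{CS^2}\prod_de^{v\tau_d^2/4}.
\]
By \eqref{e:same}, we also have $K_d\ll\Xi^{CS^2}$.

For each fixed $C$, the integral $\int W\,d|\nu|$ is $O(1)$. To see this, note that
\[
\Xi^{CS^2}\le\exp\big(\tfrac12\Xi^{1/2}+C'S^3\big),\qquad |e^{-s_j^4}|\ll e^{-|s_j|^4/2},\qquad X_j^{z_j}\ll1 .
\]
The decay of $\Psi$ handles the $\zeta_j$. For the $s_j$, take $\tau_d$ as one coordinate and use $\int\sqrt v\,e^{-v\tau^2/4}d\tau\ll1$. This proves \eqref{e:mom} and the bound $m_d=O(1)$.

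\emph{Step 5: Positivity.}
Let $a\le1$ and $r=2$. By \eqref{e:same}, $K_d-1\ll(\eta+\rho)e^{CS^3}\Xi^{CS^2}$, with constants independent of $\eta$. Hence $m_d(a,2)=\int d\nu_d+O(\eta+\rho)$. Inserting
\[
\sqrt{2\pi v}\,e^{-v\tau^2/2}=\int e^{i\tau y-y^2/2v}\,dy,
\]
we find
\[
\int d\nu_d=\int e^{(a-x_d/v)y-y^2/2v}\,w(y)^2\,dy=\int e^{(a-2)y}w(y)^2\,dy+o(1).
\]
The last integral is a positive absolute constant. We fix $\eta$ small enough, and then require $P_0$ to be large enough, that $m_d(a,2)$ exceeds half of it for $a=0,1$.
\end{proof}

\section{Large values of typical forms}

\subsection{Setup}
Fix a sign $\varepsilon$. Choose the classes $a_1,a_2$ so that, for $d_i\in\D_i$,
\[
\chi_{d_1}(N)=\varepsilon,\qquad\chi_{d_2}(p)=-\chi_{d_1}(p)\quad(p\mid N),
\]
and, in Case 2, $\chi_{d_1}(\ell)=\chi_{d_2}(\ell)=1$. The number $\omega(N)$ is even in Case 1 and odd in Case 2. So \eqref{e:root} shows that, if $\varepsilon_\phi=\varepsilon$, every twist by $d\in\D$ has root number $+1$. Any coprime pair $(d_1,d_2)\in\D_1\times\D_2$ satisfies the hypotheses of Proposition \ref{p:wald}.

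Take $u_0=u_2=\sqrt{\rho/M}$, so that $\Pi_2\asymp1/\rho$. Choose a constant $c_0>0$, independent of $P_0$, with $c_0m_d(0,2)\le\frac12m_d(1,2)$ for all $d$. Put
\[
S_i=\sum_{d\in\D_i}(y_d-c_0)R_d^2,\qquad
\mu_i=\sum_{d\in\D_i}\varpi_d\big(m_d(1,2)-c_0m_d(0,2)\big)\asymp\Pi_i .
\]
Expand the square, apply Proposition \ref{p:mom} to each term, and sum the errors by \eqref{e:avg}. The diagonal terms contribute $O(\Pi_i)$, and we obtain
\begin{equation}\label{e:var}
\E S_i=\mu_i+O(\rho\Pi_i),\qquad \E(S_i-\mu_i)^2\ll\rho\Pi_i^2+\Pi_i .
\end{equation}

Call a pair $(d_1,d_2)\in\D_1\times\D_2$ \emph{good} if $(d_1,d_2)=1$ and $\beta(d_1,d_2)\le1$, and \emph{bad} otherwise. Let $\mathcal G$ be the set of forms for which $J\le1/\rho$ and some good pair has $y_{d_1},y_{d_2}>c_0$.

\begin{lemma}\label{l:large}
If $\phi\in\mathcal G$ and $\varepsilon_\phi=\varepsilon$, then $|\phi(z)|^2\gg_{P_0}u_1u_2\log T$ at some CM point $z$ whose discriminant satisfies $|D|\le(\log T)^5$.
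\end{lemma}

\begin{proof}
Lemma \ref{l:afe} gives
\[
L(\tfrac12,\pi\otimes\chi_{d_i})\gg_{P_0}u_i\sqrt{|d_i|}\,e^{v/2},\qquad L(1,\ad\pi)\ll_{P_0}1 .
\]
By \eqref{e:beta}, $L(1,\chi_{d_1d_2})\ll_{P_0}1$. Now apply Proposition \ref{p:wald}, the bound $e^v\gg_{P_0}\log T$, and \eqref{e:size}.
\end{proof}

\subsection{Finding the second discriminant}
The next lemma says that a large $y_{d_1}$ usually has a partner, even when it is itself a rare event.

\begin{lemma}\label{l:partner}
We have $\E[1_{\mathcal G^c}\max(S_1,0)]\ll\sqrt\rho\,\Pi_1$.
\end{lemma}

\begin{proof}
Fix $d_1\in\D_1$, and put
\[
Z_{d_1}=\sum_{d_2:\ (d_1,d_2)\text{ bad}}|y_{d_2}|R_{d_2}^2 .
\]
We claim that
\begin{align*}
\E[R_{d_1}^2(S_2-\mu_2)^2]&\ll\rho\,\varpi_{d_1}\Pi_2^2,\\
\E[R_{d_1}^2Z_{d_1}]&\ll\rho\,\varpi_{d_1}\Pi_2,\\
\E[R_{d_1}^2(J+1)]&\ll\varpi_{d_1}.
\end{align*}
The first bound is proved like \eqref{e:var}, using Proposition \ref{p:mom} with up to three discriminants and $\Pi_2\asymp1/\rho$. For the second, use $|y|\le1+y^2$ and Proposition \ref{p:mom} to obtain the bound $\varpi_{d_1}\sum_{\text{bad}}\varpi_{d_2}e^{C\beta(d_1,d_2)}$, and then apply \eqref{e:avg}. The third is the case $b=1$ of Proposition \ref{p:mom}.

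Let $\mathcal B_{d_1}$ be the event that $S_2<\mu_2/2$, or $Z_{d_1}\ge\mu_2/2$, or $J>1/\rho$. Note that $J+1\ge0$ by Lemma \ref{l:afe}. So the three bounds and Markov's inequality give
\[
\E[R_{d_1}^21_{\mathcal B_{d_1}}]\ll\rho\,\varpi_{d_1}.
\]
Since $\E[y_{d_1}^2R_{d_1}^2]\ll\varpi_{d_1}$, Cauchy--Schwarz yields
\begin{equation}\label{e:obs}
\E\big[|y_{d_1}|R_{d_1}^21_{\mathcal B_{d_1}}\big]\ll\sqrt\rho\,\varpi_{d_1}.
\end{equation}

Outside $\mathcal B_{d_1}$, the terms of $S_2$ with $(d_1,d_2)$ good have sum at least $S_2-Z_{d_1}>0$. One of them therefore has $y_{d_2}>c_0$. Thus, if $\phi\notin\mathcal G$, every $d_1$ with $y_{d_1}>c_0$ satisfies $\phi\in\mathcal B_{d_1}$. For such $\phi$,
\[
\max(S_1,0)\le\sum_{d_1\in\D_1}|y_{d_1}|R_{d_1}^21_{\mathcal B_{d_1}} .
\]
Summing \eqref{e:obs} over $d_1$ completes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{t:main}}
For part (1), take $\sigma=\frac12$ and $u_1=u_2$, so that $\Pi_1\asymp1/\rho$. By \eqref{e:var}, Chebyshev's inequality and Lemma \ref{l:partner},
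\[
\PP(\mathcal G^c)\le\PP(S_1<\mu_1/2)+\frac2{\mu_1}\E[1_{\mathcal G^c}\max(S_1,0)]\ll\sqrt\rho .
\]
Apply this and Lemma \ref{l:large} for each of the two signs $\varepsilon$. Outside a set of probability $O(P_0^{-1/4})$, we get $|\phi(z)|^2\gg_{P_0}\log T$ at one of the stated CM points. Choosing $P_0$ large in terms of $\eps$ proves part (1).

For part (2), take $\varepsilon=1$ and $\sigma=\frac12-\alpha$. Let $1\le u_1\le(\log T)^{1-\sigma}$, so that $\Pi_1\ll1$. The last assertion of Proposition \ref{p:mom} and \eqref{e:var} give
\[
\E[1_{\varepsilon_\phi=1}S_1]=\tfrac12\mu_1+O(\rho\Pi_1),\qquad \E S_1^2\ll\Pi_1 .
\]
Fix $P_0$ sufficiently large. Then Lemma \ref{l:partner} gives
\[
\E[1_{\varepsilon_\phi=1}1_{\mathcal G}S_1]\ge\tfrac12\mu_1-O(\sqrt\rho\,\Pi_1)\gg\Pi_1 .
\]
By Cauchy--Schwarz,
\[
\PP(\phi\in\mathcal G,\ \varepsilon_\phi=1)\gg\Pi_1\gg_{P_0}u_1^{-2}.
\]
Finally, take $u_1=C_1K^2$ with $C_1$ large in terms of $P_0$. This is allowed for large $T$, since $2\alpha<1-\sigma$. By Lemma \ref{l:large}, the forms just counted satisfy $|\phi(z)|\ge K\sqrt{\log T}$ at one of the stated CM points. They make up a proportion $\gg K^{-4}$ of the family. \qed

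\end{document}
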